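# A construction of tensor categories without semisimple fiber functors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a pre-Tannakian category $\mathcal T$ of characteristic zero to any closed monoidal category whose homotopy category carries a suitable t-structure. The heart of the t-structure, which need not be rigid, becomes a category of modules over a commutative algebra in $\mathcal T$. For one choice of the data, $\mathcal T$ has no tensor functor to any semisimple pre-Tannakian category, or to any ultraproduct of such categories. For another choice, $\mathcal T$ contains a simple commutative algebra of length two which is not absolutely flat. The latter answers a question of Coulembier and Sherman.

## 1. Introduction

Throughout, the ground field $K$ has characteristic zero. A *pre-Tannakian category* is a $K$-linear rigid abelian symmetric monoidal category with $\operatorname{End}(\mathbf 1)=K$, finite dimensional Hom-spaces, and objects of finite length. A *tensor functor* is an exact faithful symmetric monoidal functor. Deligne [De2] proved that, over an algebraically closed field, a pre-Tannakian category of moderate growth has a tensor functor to super vector spaces.

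Beyond moderate growth one needs more targets. Deligne [De3], Knop [Kn1], [Kn2], and Harman and Snowden [HS1] have constructed a large supply of semisimple ones. These receive tensor functors from the standard non-semisimple examples, such as the abelian envelope of $\operatorname{Rep}(S_t)$ for $t\in\mathbb N$ and the categories of quasi-regular measures in [HS1]. So one may ask whether every pre-Tannakian category over $K$ maps to a semisimple one. By [De1], §8, this would reduce the classification problem to semisimple categories and the affine group schemes in them. In characteristic $p$ the Frobenius functor is an obstruction ([BEO], [CEO]). In characteristic zero every exact sequence splits over a non-zero commutative ind-algebra ([De1], §7), and no obstruction seems to have been known.

We show that the answer is negative (Theorem 5.1). There is a pre-Tannakian category over $K$ with no tensor functor to a semisimple pre-Tannakian category, none to a strongly discrete category in the sense of [HS2], and none to an ultraproduct of such categories over arbitrary fields. In particular, it is not a subcategory of an ultraproduct of representation categories of groups or supergroups.

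The example comes from a general construction. Its input is a closed symmetric monoidal category $\mathcal A$ and a t-structure on $K^b(\mathcal A)$, with heart $\mathcal B$, for which the tensor product is right exact. Its output is a pre-Tannakian category $\mathcal T(\mathcal A,\mathcal B)$ (Theorem 3.1). There is an exact, fully faithful, monoidal functor from $\mathcal B$ to the modules over a commutative algebra in this category (Theorem 4.1). For Theorem 5.1 we take for $\mathcal B$ the representations of a quiver of type $A_4$, with an unusual tensor product.

A second application concerns simple algebras. In a finite tensor category they are absolutely flat [CSZ]. Coulembier and Sherman [CSh] ask whether artinian simple algebras are absolutely flat in general. They found a simple commutative ind-algebra which is not, and left open whether it is artinian. We give a commutative counterexample of length two (Corollary 4.2).

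Our diagrams are related to the labelled partitions of [Kn2] and [Mo]. They form a wheeled completion, as in [MMS], in which all wheels are set to zero. We filter them as Knop [Kn1] filters relations by the length of their core. Passing from diagrams to an abelian category through complexes goes back to Comes and Ostrik [CO]. The closest general result is the monoidal Ringel duality of Flake and Gruber [FG]; see also [CSn] and [FGH]. There the layers of the filtration are semisimple. Ours need not be, and we use the choice of a t-structure on them to prescribe which morphisms become injective or surjective.

## 2. The construction of $\mathcal T(\mathcal A,\mathcal B)$

Let $\mathcal A$ be an essentially small $K$-linear pseudo-abelian category with finite dimensional Hom-spaces. Assume it has a bilinear symmetric monoidal structure, with unit $u$, which is *closed*: each functor $\operatorname{Hom}(-\otimes a,b)$ is represented by an object $\underline{\operatorname{Hom}}(a,b)$. The tensor product extends to the homotopy category $K^b(\mathcal A)$ of bounded complexes.

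**Definition:** A bounded t-structure on $K^b(\mathcal A)$ with heart $\mathcal B$ is *admissible* if

*i)* all objects of $\mathcal B$ have finite length, and

*ii)* $u\in\mathcal B$, and $x\otimes y\in K^b(\mathcal A)^{\le0}$ for all $x,y\in\mathcal B$.

Fix an admissible t-structure. Then $K^b(\mathcal A)^{\le 0}$ is closed under tensor products, and $x\bar\otimes y:=H^0(x\otimes y)$ is a right exact symmetric monoidal structure on $\mathcal B$. For $n\ge0$ and $x_1,\dots,x_n,y\in\mathcal B$ we have
$$\operatorname{Hom}(x_1\otimes\dots\otimes x_n,\,y[i])=\begin{cases}0&\text{if } i<0,\\ \operatorname{Hom}_{\mathcal B}(x_1\bar\otimes\cdots\bar\otimes x_n,\,y)&\text{if } i=0.\end{cases}\tag{2.1}$$

A *letter* is a symbol $a^+$ or $a^-$ with $a\in\mathcal A$. We put $(a^\pm)^*=a^\mp$. A *word* is a finite family of letters, and $ST$ denotes the disjoint union of the words $S$ and $T$. Define
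$$Q(S):=\begin{cases}\operatorname{Hom}_{\mathcal A}(a_1\otimes\dots\otimes a_n,\,b)&\text{if $S$ consists of }a_1^+,\dots,a_n^+,b^-\ (n\ge0),\\0&\text{if $S$ does not have exactly one negative letter.}\end{cases}$$
For every letter $c$, substituting one morphism into an argument of another gives a map
$$Q(Sc^*)\otimes Q(cT)\to Q(ST).\tag{2.2}$$
If several such substitutions are made along the edges of a tree, the result is independent of their order.

For every non-empty word $S$ there are a letter $|S|$ and an element $e_S\in Q(S|S|^*)$ such that substitution of $e_S$ is an isomorphism
$$Q(|S|\,T)\xrightarrow{\ \sim\ }Q(ST)\quad\text{for all words }T.\tag{2.3}$$
Indeed, let $a$ be the tensor product of the objects in the positive letters of $S$. If $S$ has no negative letter, take $|S|=a^+$ and $e_S=\mathrm{id}$. If $b^-$ is its only negative letter, take $|S|=\underline{\operatorname{Hom}}(a,b)^-$ and let $e_S$ be the evaluation. Otherwise take $|S|=0^+$. For a single letter we may take $|c|=c$.

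A *diagram* on a word $S$ is a partition $\pi$ of $S$ into non-empty blocks together with an element of $Q(B)$ for each block $B$. The diagrams span the finite dimensional space
$$P(S):=\bigoplus_\pi\ \bigotimes_{B\in\pi}Q(B).$$
We define a category $\mathcal W$ as follows.

*Objects:* All words.

*Morphisms:* $\operatorname{Hom}(S,T):=P(ST^*)$.

*Composition:* Let $f:S\to T$ and $g:T\to V$ be diagrams. Form the graph whose vertices are the blocks of $f$ and of $g$, with one edge for each letter of $T$, joining the two blocks in which that letter occurs. If the graph has a cycle (a double edge counts as one), then $gf:=0$. Otherwise apply (2.2) along all edges. Each component of the graph then yields one block of $gf$.

Composition is associative. In fact, either bracketing of a triple product vanishes if the graph formed from all three diagrams has a cycle, and is given by substitution along all of its edges otherwise. The identity of $S$ consists of the blocks $cc^*$, $c\in S$, each carrying an identity morphism.

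Disjoint union makes $\mathcal W$ symmetric monoidal. The unit $\mathbf 1$ is the empty word, so $\operatorname{End}(\mathbf 1)=K$. The identity diagram, read as a morphism $S^*S\to\mathbf 1$ or $\mathbf 1\to SS^*$, makes $S^*$ the dual of $S$.

Let $\mathcal S$ be the pseudo-abelian hull of $\mathcal W$. Then $\mathcal D:=K^b(\mathcal S)$ is a rigid symmetric monoidal triangulated category with finite dimensional Hom-spaces. The category $\mathcal T$ will be a full subcategory of $\mathcal D$.

The *rank* of a diagram $f:S\to T$ is the number of blocks which meet both $S$ and $T^*$. If $gf\ne0$ then
$$\operatorname{rk}(gf)\le\min(\operatorname{rk}f,\operatorname{rk}g).\tag{2.4}$$
Indeed, a component of the graph which meets both $S$ and $V^*$ has more than one vertex, so each of its blocks contains a letter from $T$ or $T^*$. Hence it contains a block counted by $\operatorname{rk}f$ and a block counted by $\operatorname{rk}g$.

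The words of length $k$, with the linear combinations of diagrams of rank $k$ as morphisms, form a subcategory of $\mathcal W$. Let $\mathcal P_k$ be its pseudo-abelian hull. It is a non-full subcategory of $\mathcal S$, stable under duality. Thus $\mathcal P_0$ is the category of finite dimensional vector spaces, $\mathcal P_1=\mathcal A\times\mathcal A^{\rm op}$, and
$$\operatorname{Hom}_{\mathcal P_k}(c_1\cdots c_k,\ c_1'\cdots c_k')=\bigoplus_{\sigma\in \mathfrak S_k}\ \bigotimes_i\operatorname{Hom}_{\mathcal P_1}(c_i,c'_{\sigma(i)}).\tag{2.5}$$

For a word $S$ put
$$q_kS:=\bigoplus_{(\pi,\pi')}\Big(\bigotimes_{B\in\pi\setminus\pi'}Q(B)\Big)^{\vee}\otimes\big(|B|\big)_{B\in\pi'}\ \in\mathcal P_k.\tag{2.6}$$
Here $\pi$ runs through the partitions of $S$, and $\pi'$ through the subsets of $\pi$ with $k$ elements. Let $T$ have length $k$. In a diagram $S\to T$ of rank $k$, the letters of $T^*$ lie in different blocks, all of which meet $S$. So (2.3) gives
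$$\operatorname{Hom}_{\mathcal W}(S,T)\big/(\text{diagrams of rank}<k)=\operatorname{Hom}_{\mathcal P_k}(q_kS,T),\tag{2.7}$$
naturally for $\mathcal P_k$-morphisms in $T$. By (2.4) the left side is a functor of $S$. By Yoneda's lemma, $q_k$ is therefore a functor. It extends to $\mathcal S\to\mathcal P_k$ and to $\mathcal D\to K^b(\mathcal P_k)$.

A complex $x\in K^b(\mathcal A)$ yields two mutually dual objects $x^+$ and $x^-$ of $K^b(\mathcal P_1)$. We write $\boxtimes$ for the juxtaposition functor $\mathcal P_1\times\dots\times\mathcal P_1\to\mathcal P_k$ and for its extension to complexes. Let $K^b(\mathcal P_k)^{\le0}$ be the smallest class of objects which is closed under extensions, direct summands and the shift $[1]$, and which contains all
$$x_1^{\pm}\boxtimes\dots\boxtimes x_k^{\pm}\qquad(x_i\in\mathcal B,\ \text{arbitrary signs}).\tag{2.8}$$

**Definition:** Let $\mathcal D^{\le0}$ consist of all $X\in\mathcal D$ with $q_kX\in K^b(\mathcal P_k)^{\le0}$ for every $k\ge0$. Let $\mathcal D^{\ge0}$ consist of their duals. Put
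$$\mathcal T=\mathcal T(\mathcal A,\mathcal B):=\mathcal D^{\le0}\cap\mathcal D^{\ge0}.$$

## 3. The pre-Tannakian property of $\mathcal T(\mathcal A,\mathcal B)$

**3.1. Theorem.** *Let $\mathcal A$ be as in §2 and let $\mathcal B$ be the heart of an admissible t-structure. Then $(\mathcal D^{\le0},\mathcal D^{\ge0})$ is a t-structure on $\mathcal D$. Its heart $\mathcal T$, with the tensor product of $\mathcal D$, is a pre-Tannakian category.*

We need three lemmas. The first treats a single layer $\mathcal P_k$.

**3.2. Lemma.** *The class $K^b(\mathcal P_k)^{\le0}$ and its dual form a t-structure on $K^b(\mathcal P_k)$. Every object of its heart $\mathcal H_k$ has finite length. Moreover, $\mathcal H_1=\mathcal B\times\mathcal B^{\rm op}$.*

*Proof:* The bounded homotopy category of a pseudo-abelian category is idempotent complete ([BS], Thm. 2.8). Let $\mathcal L\subseteq K^b(\mathcal P_k)$ consist of the summands of finite sums of those objects (2.8) in which all $x_i$ are simple.

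By (2.5) and the Künneth formula, $\operatorname{Hom}(L,L'[i])=0$ for $L,L'\in\mathcal L$ and $i<0$. For the same reason, two generators of $\mathcal L$ are either isomorphic or have no morphisms between them. The endomorphism ring of a generator is the skew group ring of a product of symmetric groups over a tensor product of finite dimensional division algebras. It is semisimple since $\operatorname{char}K=0$. So every morphism in $\mathcal L$ is the direct sum of an isomorphism and a zero map.

Write $\mathcal X*\mathcal Y$ for the class of all $Z$ which fit into a triangle $X\to Z\to Y\to$ with $X\in\mathcal X$ and $Y\in\mathcal Y$. This operation is associative ([BBD], 1.3.10). We claim that
$$\mathcal L[i]*\mathcal L[j]\subseteq\mathcal L[j]*\mathcal L[i]\quad\text{for }i<j.$$
The connecting morphism vanishes if $j>i+1$, and is a shifted morphism of $\mathcal L$ if $j=i+1$. In both cases $Z$ is the direct sum of an object of $\mathcal L[i]$ and an object of $\mathcal L[j]$, as required.

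Let $\mathcal K$ be the triangulated subcategory generated by $\mathcal L$. By the claim, each of its objects lies in some $\mathcal L[i_1]*\dots*\mathcal L[i_m]$ with $i_1\ge\dots\ge i_m$. Hence the extension closures of $\bigcup_{i\ge0}\mathcal L[i]$ and $\bigcup_{i\le0}\mathcal L[i]$ form a bounded t-structure on $\mathcal K$, whose heart is the extension closure of $\mathcal L$. A non-zero subobject of an indecomposable $L\in\mathcal L$ contains an indecomposable $L'\in\mathcal L$, and $L'\to L$ is then an isomorphism. Thus $L$ is simple, and all objects of the heart have finite length.

A triangulated category with a bounded t-structure is idempotent complete [LC]. So $\mathcal K$ is closed under summands. It contains all words of length $k$, because the simple objects of $\mathcal B$ generate $K^b(\mathcal A)$. Therefore $\mathcal K=K^b(\mathcal P_k)$. Every object (2.8) is an iterated extension of objects of $\mathcal L$, so $\mathcal K^{\le0}=K^b(\mathcal P_k)^{\le0}$. Its dual is $\mathcal K^{\ge0}$ since $\mathcal L^*=\mathcal L$. The description of $\mathcal H_1$ follows from that of $\mathcal L$. ∎

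The second lemma expresses multilinear forms in terms of the functors $q_k$. Let $T_1,\dots,T_r$ be words of lengths $k_1,\dots,k_r$. Call a partition of $T_1\cdots T_r$ *reduced* if each block has at least two letters, and at most one from each $T_j$. Let
$$\Phi(T_1,\dots,T_r)\subseteq P(T_1\cdots T_r)$$
be the sum of the terms with reduced partitions. This defines a contravariant multilinear functor $\Phi$ on $\mathcal P_{k_1}\times\dots\times\mathcal P_{k_r}$.

**3.3. Lemma.** *For $X_1,\dots,X_r\in\mathcal S$, the space $\operatorname{Hom}(X_1\otimes\dots\otimes X_r,\mathbf 1)$ has a finite filtration, functorial in each $X_j$, with a functorial isomorphism*
$$\operatorname{gr}\operatorname{Hom}(X_1\otimes\dots\otimes X_r,\mathbf 1)\cong\bigoplus_{k_1,\dots,k_r}\Phi(q_{k_1}X_1,\dots,q_{k_r}X_r).\tag{3.1}$$

*Proof:* We may assume that the $X_j$ are words $S_j$. A diagram on $S_1\cdots S_r$ can be read as a morphism from $S_j$ to the dual of the remaining words. Call the rank of this morphism its $j$-th rank. By (2.4), none of the $r$ ranks is increased by composition with a morphism in one of the variables. We filter by the sum of the ranks. The associated graded functor is then a direct sum of functors $G_k$, $k=(k_1,\dots,k_r)$, where $G_k$ is spanned by the diagrams whose $j$-th rank is $k_j$ for all $j$.

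Let $T_j$ have length $k_j$, let $g\in\Phi(T_1,\dots,T_r)$, and let $f_j:S_j\to T_j$ be diagrams. By (2.4), the $j$-th rank of each term of $g\circ(f_1\otimes\dots\otimes f_r)$ is at most $\operatorname{rk}f_j\le k_j$. So this composite has a class in $G_k$, which vanishes if some $f_j$ has rank less than $k_j$. The class does not change when a morphism of $\mathcal P_{k_j}$ is moved from $g$ to $f_j$. By (2.7) and Yoneda's lemma we obtain a functorial map
$$\Phi(q_{k_1}S_1,\dots,q_{k_r}S_r)\to G_k(S_1,\dots,S_r).\tag{3.2}$$

By (2.6), the source is a direct sum indexed by pairs $(\pi_j,\pi_j')$, one for each $j$, together with a reduced partition of $\pi_1'\sqcup\dots\sqcup\pi_r'$. These data correspond bijectively to the partitions $\pi$ of $S_1\cdots S_r$ with ranks $k$. Namely, $\pi_j$ is the partition induced by $\pi$ on $S_j$, and $\pi'_j$ comes from the blocks of $\pi$ which meet $S_j$ without being contained in it.

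On corresponding summands, (3.2) is a tensor product over the blocks of $\pi$. A block contained in one $S_j$ contributes an identity map. A block with pieces $B_1,\dots,B_m$ in $m\ge2$ different words contributes the map
$$Q(|B_1|\cdots|B_m|)\to Q(B_1\cdots B_m)$$
which substitutes $e_{B_1},\dots,e_{B_m}$. This is bijective by (2.3). ∎

Let $\mathcal S_n\subseteq\mathcal S$ be the full pseudo-abelian subcategory generated by the words of length at most $n$. Let $\mathcal D_n\subseteq\mathcal D$ be the essential image of $K^b(\mathcal S_n)$, and put $\mathcal D_{-1}=0$. These are thick subcategories, stable under duality, with union $\mathcal D$.

The functor $q_n$ vanishes on $\mathcal D_{n-1}$. On words of length $n$ it merely discards the diagrams of rank less than $n$. Hence it is the identity on $\mathcal P_n$, and its restriction to $\mathcal D_n$ commutes with duality.

**3.4. Lemma.** *The functor $q_n:\mathcal D_n\to K^b(\mathcal P_n)$ has kernel $\mathcal D_{n-1}$. It has a fully faithful left adjoint $\Delta_n$ and a fully faithful right adjoint $\nabla_n$. Moreover, $q_k\Delta_n=0$ for $k<n$.*

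*Proof:* For $p\in\mathcal P_n$ consider the contravariant functor $N_p:=\operatorname{Hom}(q_n(-),p)$ on $\mathcal S$. We first show, by induction on $n$, that there is a bounded complex
$$\nabla p=(\cdots\to X^{-2}\to X^{-1}\to p),\qquad X^i\in\mathcal S_{n-1},\tag{3.3}$$
such that $\operatorname{Hom}(-,\nabla p)$, augmented by $q_n$, is a resolution of $N_p$.

Take $r=2$ in Lemma 3.3. The filtration is then the one by rank. The space $\Phi(T_1,T_2)$ is $\operatorname{Hom}_{\mathcal P_k}(T_1,T_2^*)$ if both words have length $k$, and is zero if their lengths differ. Consequently, the kernel of the surjection $q_n:\operatorname{Hom}(-,p)\to N_p$ has a finite filtration with subquotients $N_{p'}$, where $p'=(q_k(p^*))^*\in\mathcal P_k$ and $k<n$. Representable functors are projective. So the induction hypothesis and the horseshoe lemma give a finite resolution of this kernel by functors represented in $\mathcal S_{n-1}$. This yields (3.3).

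Let $\mathcal R$ be the full subcategory of all $Y\in\mathcal D_n$ for which
$$q_n:\operatorname{Hom}(X,Y)\to\operatorname{Hom}(q_nX,q_nY)$$
is bijective for every $X\in\mathcal D$. It is triangulated. It contains $\nabla p$: we have $q_n\nabla p=p$, and bijectivity was just shown for shifts of objects of $\mathcal S$, which generate $\mathcal D$. The functor $q_n:\mathcal R\to K^b(\mathcal P_n)$ is fully faithful and its image contains $\mathcal P_n$. So it is an equivalence. Its inverse $\nabla_n$ is fully faithful, takes values in $\mathcal D_n$, and is right adjoint to $q_n$ on all of $\mathcal D$. By duality, $\Delta_nY:=(\nabla_n(Y^*))^*$ is a fully faithful left adjoint of the restriction of $q_n$ to $\mathcal D_n$.

The unit $X\to\nabla_nq_nX$ is invertible in $\mathcal D_n/\mathcal D_{n-1}$ for $X\in\mathcal S_{n-1}$, and by (3.3) also for $X\in\mathcal P_n$. These objects generate $\mathcal D_n$ as a thick subcategory, so the same holds for all $X\in\mathcal D_n$. In particular, $q_nX=0$ implies $X\in\mathcal D_{n-1}$.

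Finally, for $k<n$ and all $Y,Z$ we have
$$\operatorname{Hom}(q_k\Delta_nY,Z)=\operatorname{Hom}(\Delta_nY,\nabla_kZ)=\operatorname{Hom}(Y,q_n\nabla_kZ)=0,$$
since $\nabla_kZ\in\mathcal D_{n-1}$. ∎

*Proof of Theorem 3.1:* By Lemma 3.4, $\mathcal D_n$ is a recollement of $\mathcal D_{n-1}$ and $K^b(\mathcal P_n)$. The left and right adjoints $i^*$, $i^!$ of the inclusion of $\mathcal D_{n-1}$ are given by the triangles
$$\Delta_nq_nX\to X\to i^*X\to,\qquad i^!X\to X\to\nabla_nq_nX\to.\tag{3.4}$$
Assume inductively that $\mathcal D^{\le0}$ and $\mathcal D^{\ge0}$ cut out a t-structure on $\mathcal D_{n-1}$. By Lemma 3.2 and the gluing theorem ([BBD], 1.4.10), the classes
$$\{X\mid q_nX\in K^b(\mathcal P_n)^{\le0},\ i^*X\in\mathcal D^{\le0}\},\qquad\{X\mid q_nX\in K^b(\mathcal P_n)^{\ge0},\ i^!X\in\mathcal D^{\ge0}\}$$
form a t-structure on $\mathcal D_n$. Both $q_n$ and the inclusion of $\mathcal D_{n-1}$ are t-exact for it.

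By (3.4) and Lemma 3.4, $q_ki^*X=q_kX$ for $k<n$. So the first class is $\mathcal D_n\cap\mathcal D^{\le0}$. Duality interchanges $i^*$ and $i^!$, so the second class is $\mathcal D_n\cap\mathcal D^{\ge0}$. This completes the induction. Passing to the union over $n$, we get a t-structure on $\mathcal D$. In particular, $\mathcal T$ is abelian. It is closed under duals and contains $\mathbf 1$.

Next we prove finite length. Put $\mathcal T_n:=\mathcal T\cap\mathcal D_n$. The functor $q_n:\mathcal T_n\to\mathcal H_n$ is exact with kernel $\mathcal T_{n-1}$. Thus each $\mathcal T_n$ is a Serre subcategory of $\mathcal T$. Let $X_1\subseteq X_2\subseteq\cdots$ be subobjects of $X\in\mathcal T_n$. By Lemma 3.2, the chain $q_nX_j$ is constant from some index $m$ on. For $j\ge m$ the object $X_j/X_m$ lies in $\mathcal T_{n-1}$. By adjunction it is contained in the image of
$$H^0i^!(X/X_m)\to X/X_m.$$
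This image has finite length by induction on $n$. So $X$ is noetherian. The same is true of $X^*$, so $X$ is also artinian.

It remains to show that $\mathcal T$ is closed under tensor products. We claim that
$$H^i\,\Phi(Y_1,Y_2,Y_3)=0\quad\text{for }i<0\text{ and }Y_j\in K^b(\mathcal P_{k_j})^{\le0},\tag{3.5}$$
where $\Phi$ of complexes means the total complex. In each variable, this property is preserved by extensions, summands and $[1]$. So we may assume that all $Y_j$ have the form (2.8). Then $\Phi(Y_1,Y_2,Y_3)$ is a direct sum, over reduced partitions, of tensor products with one factor for each block. A block has two or three members. Its factor is therefore zero, or one of the complexes
$$\operatorname{Hom}^\bullet_{\mathcal A}(x,z),\qquad\operatorname{Hom}^\bullet_{\mathcal A}(x\otimes y,z)\qquad(x,y,z\in\mathcal B).$$
By (2.1) these have no cohomology in negative degrees. This proves (3.5).

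Now let $X_1,X_2,X_3\in\mathcal D^{\le0}$. The filtration of Lemma 3.3 is functorial, so it is a finite filtration of $\operatorname{Hom}^\bullet(X_1\otimes X_2\otimes X_3,\mathbf 1)$ by subcomplexes. From (3.1) and (3.5) we get
$$\operatorname{Hom}_{\mathcal D}(X_1\otimes X_2,\,X_3^*[-1])=H^{-1}\operatorname{Hom}^\bullet(X_1\otimes X_2\otimes X_3,\mathbf 1)=0.$$
Every object of $\mathcal D^{\ge1}$ has the form $X_3^*[-1]$. Hence $X_1\otimes X_2\in\mathcal D^{\le0}$. By duality, $\mathcal D^{\ge0}$ is closed under tensor products as well, and so is $\mathcal T$. ∎

## 4. Realization of $\mathcal B$ by modules

For $x\in K^b(\mathcal A)$ let $\langle x\rangle$ be the complex $x^+$, regarded as an object of $\mathcal D$.

**4.1. Theorem.** *The assignment $x\mapsto\langle x\rangle$ is an exact functor $\mathcal B\to\mathcal T$ with the following properties.*

*i) For $n\ge0$ there are isomorphisms, compatible with substitution and with permutations,*
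$$\operatorname{Hom}_{\mathcal T}(\langle x_1\rangle\otimes\dots\otimes\langle x_n\rangle,\langle y\rangle)=\operatorname{Hom}_{\mathcal B}(x_1\bar\otimes\cdots\bar\otimes x_n,\,y).$$
*In particular, the functor is fully faithful, $U:=\langle u\rangle$ is a commutative algebra, and each $\langle x\rangle$ is a $U$-module.*

*ii) The natural morphism $\langle x\rangle\otimes_U\langle y\rangle\to\langle x\bar\otimes y\rangle$ is an isomorphism.*

*iii) If $u$ is simple in $\mathcal B$ and $\operatorname{End}(u)=K$, then $U$ has length two and has no ideals other than $0$ and $U$.*

*Proof:* Let $x\in\mathcal B$. By (2.6),
$$q_0\langle x\rangle=0,\qquad q_1\langle x\rangle=x^+,\qquad q_0(\langle x\rangle^*)=\operatorname{Hom}^\bullet(u,x)^\vee,\qquad q_1(\langle x\rangle^*)=x^-,$$
and the higher $q_k$ vanish. The third complex has no cohomology in positive degrees, by (2.1). So $\langle x\rangle\in\mathcal T$. The functor is exact because it preserves triangles.

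*i)* In a non-zero diagram, every block contains a negative letter. Hence a non-zero diagram $a_1^+\cdots a_n^+\to b^+$ has a single block, and these diagrams form the space $\operatorname{Hom}_{\mathcal A}(a_1\otimes\dots\otimes a_n,b)$. They compose by substitution. Now pass to complexes and use (2.1). The same observation shows that
$$\operatorname{Hom}_{\mathcal D}(\langle x_1\rangle\otimes\dots\otimes\langle x_n\rangle,\mathbf 1[i])=0\quad\text{for }n\ge1\text{ and all }i.\tag{4.1}$$

*ii)* Let $\mu_1,\mu_2:\langle x\rangle\otimes U\otimes\langle y\rangle\to\langle x\rangle\otimes\langle y\rangle$ be the two actions, and let $C\in\mathcal T_2$ be the cokernel of $\mu_1-\mu_2$. The functors $H^0q_k$ are right exact on $\mathcal T$, by the definition of $\mathcal D^{\le0}$.

By (2.6), $q_2$ of the source has three summands, one for each partition of $\{x,u,y\}$ into two blocks. The morphisms $q_2\mu_1$ and $q_2\mu_2$ are the projections onto two different summands, both isomorphic to $x^+\boxtimes y^+$. So their difference is a split epimorphism. Thus $q_2C=0$, which means $C\in\mathcal T_1$.

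The morphisms $q_1\mu_1$ and $q_1\mu_2$ both equal the canonical isomorphism $(x\otimes u\otimes y)^+\to(x\otimes y)^+$. So $q_1C=(x\bar\otimes y)^+$, and the natural morphism $\gamma:C\to\langle x\bar\otimes y\rangle$ becomes invertible under $q_1$. Its kernel and cokernel therefore lie in $\mathcal T_0$, that is, they are sums of copies of $\mathbf 1$. By (4.1) with $n=1$ and $i=0,1$, $\gamma$ is a split epimorphism. By (4.1) with $n=2$, $\operatorname{Hom}(C,\mathbf 1)=0$. Hence $\ker\gamma=0$.

*iii)* We have $\operatorname{Hom}(\mathbf 1,U)=K$. Put $L:=U/\mathbf 1$. Then $\operatorname{Hom}(L,\mathbf 1)=0$ by (4.1), and $\operatorname{Hom}(\mathbf 1,L)=0$ because $\operatorname{Hom}_{\mathcal D}(\mathbf 1,\mathbf 1[1])=0$. The object $q_1L=u^+$ is simple. So for any subobject $L'\subseteq L$, either $L'$ or $L/L'$ lies in $\mathcal T_0$ and is therefore zero. Thus $L$ is simple. Since $\operatorname{Hom}(U,\mathbf 1)=0$, the only non-zero proper subobject of $U$ is $\mathbf 1$. It generates $U$ as an ideal. ∎

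A commutative algebra $U$ in $\mathcal T$ is *absolutely flat* if all its modules are flat. This is equivalent to all finitely presented $U$-modules being dualizable ([CSh], §3.3). An algebra which is an object of $\mathcal T$ is automatically artinian and finitely generated.

**4.2. Corollary.** *There is a pre-Tannakian category over $K$ which contains a simple commutative algebra of length two that is not absolutely flat.*

*Proof:* Let $\mathcal A=\mathcal B$ be the category of finite dimensional graded spaces $V_0\oplus V_1$, with the graded tensor product truncated above degree one. It is semisimple with two simple objects $u$ and $w$, hence closed. The standard t-structure is admissible, and $w\otimes w=0$.

By Theorem 4.1, the algebra $U$ is simple of length two, and $M=\langle w\rangle$ is a non-zero finitely presented module with $M\otimes_UM=0$. If $M$ had a dual $M^\vee$, it would be a retract of $M\otimes_UM^\vee\otimes_UM=0$. ∎

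## 5. A category without semisimple fiber functors

Let $\mathcal V$ be a pre-Tannakian category over any field. It is *geometrically reductive* if, for each non-zero morphism $X\to\mathbf 1$, the induced morphism $\operatorname{Sym}^nX\to\mathbf 1$ splits for some $n\ge1$. Semisimple categories have this property with $n=1$.

The category $\mathcal V$ is *strongly discrete* if every object is a quotient of an étale algebra, that is, of a commutative algebra with perfect trace form. By [HS2], over an algebraically closed field such categories are representation categories of pro-oligomorphic groups with a measure.

**5.1. Theorem.** *Over every field $K$ of characteristic zero there is a pre-Tannakian category which has no tensor functor to any of the following, even if the target is defined over an extension of $K$:*

*i) a semisimple, or more generally a geometrically reductive, pre-Tannakian category;*

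*ii) a strongly discrete pre-Tannakian category;*

*iii) an ultraproduct of pre-Tannakian categories, over arbitrary fields, each of which has a tensor functor to a category as in i) or ii).*

The obstruction is the following structure.

**Definition:** An *interval* in a rigid abelian symmetric monoidal category consists of a commutative associative algebra $A$, not required to have a unit, an $A$-module $\Omega$, an injective derivation $d:A\to\Omega$, and a non-zero multiplicative morphism $\varepsilon:A\to\mathbf 1$.

The model, which is of infinite dimension, is the algebra of smooth functions on $[0,1]$ vanishing at $0$, with the exterior derivative and evaluation at $1$. Tensor functors preserve intervals. So the theorem follows from the next two lemmas.

**5.2. Lemma.** *No category as in i), ii) or iii) contains an interval.*

*Proof:* Suppose $(A,\Omega,d,\varepsilon)$ is an interval, and write $\Gamma=\operatorname{Hom}(\mathbf 1,-)$. In cases *i)* and *ii)* we first find a commutative algebra $E$ and an element $y\in\Gamma(A\otimes E)$ such that $c:=(\varepsilon\otimes1)(y)\in\Gamma(E)$ is not nilpotent.

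In case *i)* take $E=\mathbf 1$. Compose a splitting $\mathbf 1\to\operatorname{Sym}^nA$ of $\operatorname{Sym}^n\varepsilon$ with the product $\operatorname{Sym}^nA\to A$. This gives $y$ with $c=1$.

In case *ii)* choose an epimorphism $f:E\to A$ with $E$ étale. Under the self-duality of $E$, the morphism $f$ becomes an element $y$, and $\varepsilon f\ne0$ becomes $c$. Suppose $c$ is nilpotent. The ideals $c^iE$ then form a finite filtration of $E$, and $cE$ acts by zero on its subquotients. By additivity of traces, the trace $E\to\mathbf 1$ vanishes on $cE$. Since $c\neq0$, this contradicts the perfectness of the trace form.

In both cases $y$ is a non-nilpotent element of the finite dimensional commutative algebra $\Gamma(A\otimes E)$. So this algebra contains an idempotent $e\ne0$. The morphism $d$ induces an injective derivation $\Gamma(A\otimes E)\to\Gamma(\Omega\otimes E)$. From $e^2=e$ we get $de=2e\,de$. Multiplying by $e$ gives $e\,de=0$. Hence $de=0$, a contradiction.

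An interval is described by finitely many equations between morphisms, the vanishing of one kernel, and the non-vanishing of one morphism. So an interval in an ultraproduct yields one in almost every factor. This reduces *iii)* to the other two cases. ∎

**5.3. Lemma.** *There are $\mathcal A$ and an admissible t-structure on $K^b(\mathcal A)$ such that $\mathcal T(\mathcal A,\mathcal B)$ contains an interval.*

*Proof:* Let $\mathcal G$ be the category of quadruples $V=(V_0;V_1,V_2,V_3)$ of finite dimensional spaces with linear maps $\rho_i:V_i\to V_0$, $i=1,2,3$. Define
$$(V\otimes W)_i=V_i\otimes W_i\quad(i=0,2,3),\qquad(V\otimes W)_1=(V_1\otimes W_0)\oplus(V_0\otimes W_1).$$
The structure maps are $\rho_i\otimes\rho_i$ for $i=2,3$, and $(\rho_1\otimes1,\,1\otimes\rho_1)$ for $i=1$. With the constraints of vector spaces, this is an exact symmetric monoidal structure on $\mathcal G$. Consider the objects
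$$u=(K;0,K,K),\quad a=(K;K,K,0),\quad w=(0;K,0,0),\quad r=(0;0,K,0),$$
where all maps $K\to K$ are identities. The object $u$ is the unit, and
$$a\otimes a\cong a\oplus w,\quad a\otimes w\cong w,\quad a\otimes r\cong r\otimes r\cong r,\quad w\otimes w=w\otimes r=0.\tag{5.1}$$
Hence the finite direct sums of $u,a,w,r$ form a full monoidal subcategory $\mathcal A$ of $\mathcal G$.

For $V\in\mathcal G$ we have
$$\begin{aligned}\operatorname{Hom}(V,u)&=(V_0/\rho_1V_1)^\vee,&\operatorname{Hom}(V,w)&=V_1^\vee,\\ \operatorname{Hom}(V,a)&=(V_0/\rho_3V_3)^\vee,&\operatorname{Hom}(V,r)&=V_2^\vee.\end{aligned}\tag{5.2}$$
So each of the four objects has endomorphism ring $K$, and $\mathcal A$ is pseudo-abelian. Up to scalars, the only other non-zero morphisms among them are
$$u\xrightarrow{\ \eta\ }r\xleftarrow{\ \varepsilon\ }a\xrightarrow{\ d\ }w.\tag{5.3}$$
We normalize each of these to be the identity on the non-zero component of its target.

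*The category $\mathcal A$ is closed.* By (5.3), a linear contravariant functor $H$ from $\mathcal A$ to finite dimensional spaces is a quiver representation
$$H(u)\leftarrow H(r)\to H(a)\leftarrow H(w).$$
It is representable if and only if it is projective, that is, if and only if $H(r)\to H(u)$ and $H(r)\oplus H(w)\to H(a)$ are injective. This holds for $H=\operatorname{Hom}(-\otimes b,b')$, because $u\to r$ and $a\to r\oplus w$ are epimorphisms of $\mathcal G$ and $\otimes$ is exact on $\mathcal G$.

*The algebra structure.* Let $a\otimes a\to a$, $a\otimes w\to w$ and $r\otimes r\to r$ be the morphisms which are the identity in components $0$, $1$ and $2$, respectively. By (5.2), an equation between morphisms to $a$, $w$ or $r$ may be checked in that one component. It follows that $a$ and $r$ are commutative associative algebras, $\eta$ is a unit of $r$, $\varepsilon$ is multiplicative, and $w$ is an $a$-module. In component $1$, the product of $a$ is the sum of the two projections $K\oplus K\to K$. These projections are the two terms of the Leibniz rule. Thus $d$ is a derivation.

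*The t-structure.* Let $\mathcal B$ be the category of finite dimensional representations of the quiver $1\to2\to3\to4$. Let $M_{ij}$ be the indecomposable one supported on $\{i,\dots,j\}$. Then $\operatorname{Hom}(M_{ij},M_{kl})$ is $K$ if $k\le i\le l\le j$, and zero otherwise. Comparing with (5.3), we see that
$$u\mapsto M_{33},\qquad r\mapsto M_{23},\qquad a\mapsto M_{24},\qquad w\mapsto M_{14}$$
identifies $\mathcal A$ with a full additive subcategory of $\mathcal B$. In $\mathcal B$, the morphisms $\eta$ and $d$ are injective, and $\varepsilon$ is surjective.

The category $\mathcal B$ is hereditary, and $M_{14}$, $M_{24}$ are projective. For a representation $N$,
$$\operatorname{Ext}^1(M_{33},N)=\operatorname{coker}(N_3\to N_4),\qquad\operatorname{Ext}^1(M_{23},N)=\operatorname{coker}(N_2\to N_4).$$
Both vanish for $N\in\mathcal A$. Hence $K^b(\mathcal A)\to D^b(\mathcal B)$ is fully faithful. Its image contains the four simple objects
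$$M_{11}=\operatorname{coker}d,\qquad M_{22}=\operatorname{coker}\eta,\qquad M_{33}=u,\qquad s:=M_{44}=\ker\varepsilon.\tag{5.4}$$
So it is an equivalence. We give $K^b(\mathcal A)$ the t-structure with heart $\mathcal B$.

By (5.4), $K^b(\mathcal A)^{\le0}$ is generated under extensions and $[1]$ by $\mathcal A$ and $s$. Here $s$ is the complex $a\to r$ in degrees $0$ and $1$. Since $\mathcal A\otimes\mathcal A\subseteq\mathcal A\subseteq\mathcal B$, admissibility has to be checked only for products with $s$. We use (5.1):

- The morphism $\varepsilon\otimes\mathrm{id}_r$ is invertible, so $s\otimes r=0$.
- We have $r\otimes w=0$, so $s\otimes w\cong w$.
- The morphism $\varepsilon\otimes\mathrm{id}_a$ is a non-zero morphism $a\oplus w\to r$. By (5.3) it is a multiple of $(\varepsilon,0)$, so $s\otimes a\cong s\oplus w$.
- The triangle $s\otimes s\to s\otimes a\to s\otimes r\to$ now gives $s\otimes s\cong s\oplus w$.

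All these objects lie in $\mathcal B$. Thus the t-structure is admissible.

*The interval.* By Theorem 3.1, $\mathcal T=\mathcal T(\mathcal A,\mathcal B)$ is pre-Tannakian. By Theorem 4.1, $\langle a\rangle$ is a commutative associative algebra in $\mathcal T$, and $\langle d\rangle:\langle a\rangle\to\langle w\rangle$ is an injective derivation. Moreover, $\langle\varepsilon\rangle$ is a surjective homomorphism onto the non-zero unital algebra $\langle r\rangle$. The unit of $\langle r\rangle$ identifies $\mathbf 1$ with a subalgebra. Let $A\subseteq\langle a\rangle$ be its preimage. Then $A$, the module $\Omega=\langle w\rangle$, and the restrictions of $\langle d\rangle$ and $\langle\varepsilon\rangle$ form an interval. ∎

This completes the proof of Theorem 5.1.

## 6. Examples and final remarks

Here are two general sources of admissible t-structures.

1. Let $\mathcal A$ be semisimple with finitely many simple objects. Then every bilinear symmetric monoidal structure on $\mathcal A$ is closed, and the standard t-structure is admissible. Vector spaces graded by a finite commutative monoid are an example.

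2. Let $\mathcal A$ be the category of finitely generated projective modules over a finite dimensional algebra $\Lambda$ of finite global dimension, with any closed symmetric monoidal structure. The t-structure whose heart consists of all finite dimensional $\Lambda$-modules is admissible, since $K^b(\mathcal A)^{\le0}$ is represented by the complexes in non-positive degrees.

**Remarks:** 1. The second example applies to the category $\mathcal A$ of Lemma 5.3, but for that t-structure $\varepsilon$ is not surjective. The categories $\mathcal S$ and $\mathcal D$ are the same for both choices. So it is the choice of $\mathcal B$ which turns (5.3) into an interval.

2. The subquotients of tensor constructions on $A\oplus\Omega$ and its dual form a pre-Tannakian subcategory which still contains the interval. Thus the category in Theorem 5.1 may be taken to be generated by one object.

3. The representations of an affine group scheme in a category $\mathcal V$ have a forgetful tensor functor to $\mathcal V$. So the category of Theorem 5.1 is not such a representation category for any $\mathcal V$ listed there. Harman and Snowden [HS2] propose, as a working hypothesis, that all pre-Tannakian categories of characteristic zero come from "algebraic-oligomorphic" groups. Any precise form of this hypothesis must therefore allow more than group schemes in strongly discrete categories.

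4. We do not know whether an interval can exist in a pre-Tannakian category of characteristic zero which has enough projectives, or in one whose objects are only subquotients of étale algebras.
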